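\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb, a4wide, enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\epsilon}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\DeclareMathOperator{\dist}{dist}

\title{A counterexample to the basis version of a theorem of Johnson and Rosenthal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A \emph{chain} of length $m$ in a Banach space $X$ is a sequence of closed subspaces $\{0\}=Y_0\subset Y_1\subset\dots\subset Y_m=X$, and its \emph{factors} are the spaces $Y_r/Y_{r-1}$. Johnson and Rosenthal proved in 1972 that every separable Banach space has a chain of length 2 whose factors have finite-dimensional decompositions. It is an old question whether the two factors can be given Schauder bases. We answer it negatively by constructing a separable uniformly convex space in which every chain, of whatever finite length, has a factor with no basis. The $d$-dimensional subspaces of this space can be made to depart from Euclidean space arbitrarily slowly as $d$ grows.
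\end{abstract}

\section{Introduction}

A celebrated example of Enflo \cite{Enflo} shows that a separable Banach space need not have a Schauder basis. Nevertheless, spaces with bases occur inside and below every separable infinite-dimensional space. A classical argument of Mazur provides an infinite-dimensional subspace with a basis, and Johnson and Rosenthal \cite{JR} found an infinite-dimensional quotient with a basis. It is natural to try to do both at once, so that the subspace and the quotient together account for the whole space.

Johnson and Rosenthal came close to this. Recall that a \emph{finite-dimensional decomposition} of a space $W$ is given by bounded finite-rank projections $0=P_0,P_1,P_2,\dots$ such that $P_sP_t=P_{\min\{s,t\}}$ and $P_tw\to w$ for every $w\in W$. Its \emph{blocks} are the ranges of the operators $P_t-P_{t-1}$, and its \emph{constant} is the finite number $\sup_t\|P_t\|$. Having a basis is the same as having such a decomposition with blocks of dimension at most 1. (We allow zero blocks, so finite-dimensional spaces have bases.)

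\begin{theorem}[Johnson and Rosenthal \cite{JR}]\label{thm:JR}
Every separable Banach space $X$ has a closed subspace $Y$ such that both $Y$ and $X/Y$ have finite-dimensional decompositions.
\end{theorem}

This leaves the following question, for which see \cite[Section 1.g]{LT} and \cite[Chapter 4]{FHHMZ}.

\begin{question}\label{q:main}
Does every separable Banach space $X$ have a closed subspace $Y$ such that both $Y$ and $X/Y$ have Schauder bases?
\end{question}

Positive results for spaces that contain $c_0$ were obtained by Lusky \cite{Lusky}. In the other direction, Gluskin \cite{Gluskin} and Szarek \cite{Szarek83} constructed finite-dimensional spaces with large basis constants, and Szarek \cite{Szarek87} went on to build a superreflexive space that has a finite-dimensional decomposition and no basis. Mankiewicz and Nielsen \cite{MN} extended his example so that suitably large subspaces also fail to have bases. A negative answer to Question \ref{q:main} requires more, since $Y$ may have any size and need bear no relation to any given decomposition of $X$. To the best of our knowledge the question has remained open.

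We shall show that the answer is no, and that it does not help to allow more than two pieces. By a \emph{chain of length $m$} in $X$ we mean a sequence of closed subspaces $\{0\}=Y_0\subset Y_1\subset\dots\subset Y_m=X$, and we call the spaces $Y_r/Y_{r-1}$ its \emph{factors}. A $d$-dimensional space is \emph{$C$-Euclidean} if its Banach--Mazur distance from $\ell_2^d$ is at most $C$. All spaces are real, and $|\cdot|$ denotes the Euclidean norm.

\begin{theorem}\label{thm:main}
Let $\omega:\N\to[2,\infty)$ tend to infinity. There is a uniformly convex Banach space $X$, which is the $\ell_2$-sum of a sequence of finite-dimensional spaces, with the following properties.
\begin{enumerate}[(i)]
\item Every chain of finite length in $X$ has a factor that has no Schauder basis, and indeed no finite-dimensional decomposition with blocks of bounded dimension.
\item For every $d$, every $d$-dimensional subspace of $X$ is $\omega(d)$-Euclidean.
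\end{enumerate}
In particular, for every closed subspace $Y\subset X$, at least one of $Y$ and $X/Y$ has no basis.
\end{theorem}

Our plan resembles that of a paper of Gowers and Wyczesany \cite{GW} on well-complemented almost Euclidean planes. They combine a Euclidean norm with a small multiple of an $\ell_1$ norm, the two being in random relative position. They show that a projection of the kind they wish to exclude produces approximate eigenvectors, which must lie near one of two complementary eigenspaces. A contradiction then comes from the scarcity of sparse or few-valued vectors, together with a connectedness argument. Our argument has a similar outline, though we do not use their results. Where they have $\ell_1$ we have $\ell_p$ with $p$ slightly less than 2, where they have the sum of the two norms we have an infimal convolution, and our connectedness argument runs along the projections $P_t$ instead of round a circle.

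Our norm is of the type introduced by Gluskin. The principle that operators on such spaces are nearly scalar comes from work of Gluskin, Szarek and Mankiewicz, which is surveyed in \cite{MT}. The way we assemble the finite-dimensional pieces is that of Szarek \cite{Szarek87}, whose theorem corresponds to chains of length 1. What we add is a means of transferring the principle to a factor of an arbitrary chain. This has two parts: a probabilistic estimate that holds simultaneously for all contractive images of the random vectors (Lemma \ref{lem:random}), and a choice of factor made by looking for a gap in the distances from a Gaussian vector to the members of the chain (Proposition \ref{prop:main}).

\section{Approximate eigenvectors}

We begin by isolating a property of a space that prevents it from having a basis with small constant. For a random vector $\xi$ in a normed space, write $\|\xi\|_{L_2}=(\E\|\xi\|^2)^{1/2}$. All our random vectors will be linear images of finite-dimensional Gaussian vectors.

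\begin{definition}\label{def:eigen}
Let $W$ be a Banach space and let $\delta>0$. A random vector $\xi$ in $W$ with $0<\|\xi\|_{L_2}<\infty$ is a \emph{$\delta$-eigenvector} of $W$ if the following hold.
\begin{enumerate}[(a)]
\item For every bounded operator $S$ on $W$ there is a (non-random) scalar $c$ such that $\|S\xi-c\xi\|_{L_2}\leq\delta\|S\|\,\|\xi\|_{L_2}$.
\item If $S$ has rank 1, then this inequality holds with $c=0$.
\end{enumerate}
\end{definition}

The next lemma is the counterpart of the step in \cite{GW} that places an approximate eigenvector near one of two eigenspaces.

\begin{lemma}\label{lem:dichotomy}
Let $\xi$ be a $\delta$-eigenvector of $W$ with $\|\xi\|_{L_2}=1$. Let $\lambda\geq1$, let $P$ be a projection on $W$ with $\|P\|\leq\lambda$, and let $Q=I-P$. Then either $\|P\xi\|_{L_2}\leq2\delta\lambda^2$ or $\|Q\xi\|_{L_2}\leq4\delta\lambda^2$.
\end{lemma}

\begin{proof}
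Choose $c$ with $\|P\xi-c\xi\|_{L_2}\leq\delta\lambda$. Applying $P$ and $Q$ to $P\xi-c\xi$, and noting that $\|Q\|\leq2\lambda$, we obtain
\[|1-c|\,\|P\xi\|_{L_2}\leq\delta\lambda^2\qquad\text{and}\qquad|c|\,\|Q\xi\|_{L_2}\leq2\delta\lambda^2.\]
At least one of $|c|$ and $|1-c|$ is at least $1/2$.
\end{proof}

The projections of a decomposition start on one side of this dichotomy and finish on the other, and condition (b) makes it hard for them to cross.

\begin{lemma}\label{lem:nobasis}
Suppose that $W$ has a $\delta$-eigenvector, and also a finite-dimensional decomposition with constant at most $\lambda$ and blocks of dimension at most $d$. Then $8d\delta\lambda^2\geq1$.
\end{lemma}

\begin{proof}
Since $W\ne\{0\}$, both $d$ and $\lambda$ are at least 1, so we may assume that $2\delta\lambda^2<1$. Let $\xi$ be a $\delta$-eigenvector with $\|\xi\|_{L_2}=1$. By dominated convergence $\|P_t\xi\|_{L_2}\to1$, so there is a least $t\geq1$ with $\|P_t\xi\|_{L_2}>2\delta\lambda^2$. Then $\|P_{t-1}\xi\|_{L_2}\leq2\delta\lambda^2$, and Lemma \ref{lem:dichotomy} gives $\|(I-P_t)\xi\|_{L_2}\leq4\delta\lambda^2$.

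Using an Auerbach basis of its range, we can write $P_t-P_{t-1}$ as a sum of at most $d$ operators of rank 1, each of norm at most $2\lambda$. Hence $\|(P_t-P_{t-1})\xi\|_{L_2}\leq2d\delta\lambda$. Adding the three estimates, we find that
\[1\leq2\delta\lambda^2+2d\delta\lambda+4\delta\lambda^2\leq8d\delta\lambda^2.\qedhere\]
\end{proof}

Our task is therefore to find spaces in which every short chain has a factor with a $\delta$-eigenvector for some very small $\delta$.

\section{The norm and its short vectors}

Fix $0<\eta<1$ and $1<p<2$. In this section and the next, $n$ tends to infinity, and constants implied by $O(\cdot)$ may depend on $\eta$ and $p$. Let $N=\lceil n\log n\rceil$. Write $\gamma$ for a centred Gaussian vector in $\R^n$ with covariance $n^{-1}I$, so that $\E|\gamma|^2=1$. Let $g_1,\dots,g_N$ be independent copies of $\gamma$, and define $\Gamma:\R^N\to\R^n$ by $\Gamma a=\sum_ia(i)g_i$. Our basic space is $Z=(\R^n,\|\cdot\|)$, where
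\begin{equation}\label{eq:norm}
\|x\|=\inf\Big\{\big(|y|^2+\eta^2\|a\|_p^2\big)^{1/2}:\ x=y+\Gamma a\Big\}.
\end{equation}
Thus $Z$ is isometric to a quotient of $\ell_2^n\oplus_2\ell_p^N$.

\begin{lemma}\label{lem:Gamma}
With probability tending to 1, the following inequalities hold for every $a\in\R^N$:
\begin{align}
|\Gamma a|&\leq2(N/n)^{1/2}|a|,\label{eq:frame}\\
|\Gamma a|&\leq\sqrt2\,|a|+\tfrac14\eta^2\|a\|_p.\label{eq:sparse}
\end{align}
\end{lemma}

\begin{proof}
An $n\times N$ matrix of independent standard Gaussians has operator norm at most $\sqrt N+\sqrt n+t$ with probability at least $1-e^{-t^2/2}$ \cite[Theorem II.13]{DS}. Taking $t=\sqrt n$ gives \eqref{eq:frame}, since $N/n\to\infty$.

Each of the quantities $|g_i|^2-1$ and $\langle g_i,g_j\rangle$ with $i\ne j$ is an average of $n$ independent centred subexponential variables. By Bernstein's inequality it exceeds $n^{-1/3}$ in modulus with probability at most $2\exp(-c_0n^{1/3})$, where $c_0>0$ is absolute. So with probability tending to 1 none of them does. In that case every $b\in\R^N$ with at most $k=\lfloor n^{1/3}\rfloor$ non-zero coordinates satisfies
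\[|\Gamma b|^2\leq|b|^2+n^{-1/3}\|b\|_1^2\leq2|b|^2.\]

Given $a$, let $b$ be its restriction to $k$ coordinates of largest modulus. Then $\|a-b\|_\infty\leq k^{-1/p}\|a\|_p$, and therefore $|a-b|\leq k^{1/2-1/p}\|a\|_p$. By \eqref{eq:frame},
\[|\Gamma a|\leq\sqrt2\,|a|+2(N/n)^{1/2}k^{1/2-1/p}\|a\|_p.\]
The coefficient of $\|a\|_p$ tends to zero because $p<2$, which proves \eqref{eq:sparse}.
\end{proof}

Define $\tau>0$ by the equation $\tau^{2-p}\eta^{-p}=\eta^2/4$, and let
\[\A=\{a\in\tau\mathbb Z^N:\|a\|_p\leq1/\eta\}\qquad\text{and}\qquad\Sigma=\Gamma\A.\]
A vector in $\A$ has at most $s=\lceil(\eta\tau)^{-p}\rceil$ non-zero coordinates, each of modulus at most $1/\eta$. Since $s$ and $\tau$ do not depend on $n$, the cardinality of $\A$ satisfies
\begin{equation}\label{eq:count}
\#\A=O(N^s).
\end{equation}

\begin{corollary}\label{cor:short}
Suppose that \eqref{eq:sparse} holds for every $a$. Then
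\begin{enumerate}[(i)]
\item $|\Gamma a|\leq2\|a\|_p$ for every $a\in\R^N$;
\item $\|x\|\leq|x|\leq(3/\eta)\|x\|$ for every $x\in\R^n$, and $\|g_i\|\leq\eta$ for every $i$;
\item if $\|a\|_p\leq1/\eta$, then $\Gamma a$ is within Euclidean distance $\eta$ of $\Sigma$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) holds because $|a|\leq\|a\|_p$. If $x=y+\Gamma a$, then (i) and the Cauchy--Schwarz inequality give
\[|x|\leq|y|+2\|a\|_p\leq(1+4/\eta^2)^{1/2}\big(|y|^2+\eta^2\|a\|_p^2\big)^{1/2},\]
so $|x|\leq(3/\eta)\|x\|$. The rest of (ii) is immediate from \eqref{eq:norm}.

For (iii), round each coordinate of $a$ towards zero to a multiple of $\tau$, obtaining $a'\in\A$. The vector $b=a-a'$ has $\|b\|_\infty\leq\tau$ and $\|b\|_p\leq1/\eta$, so $|b|^2\leq\tau^{2-p}\eta^{-p}=\eta^2/4$. By \eqref{eq:sparse}, $|\Gamma b|\leq\eta/\sqrt2+\eta/4\leq\eta$.
\end{proof}

The corollary contains the observation on which the proof rests. The vectors $g_i$ are far shorter in $Z$ than in $\ell_2^n$, and every vector in the unit ball of $Z$ that shares this feature is close to the set $\Sigma$, whose size is only polynomial in $n$.

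\section{Plan of the proof and some preparatory lemmas}

Let $F$ be a space that almost satisfies the parallelogram law, and suppose that we are given a short chain in $Z\oplus_2F$. The argument has the following four steps.

\begin{enumerate}
\item For some $r$, the Gaussian vector $\gamma$ is much closer to $Y_r$ than to $Y_{r-1}$. A small linear correction of the natural map therefore gives a map $u$ from $\R^n$ to the factor $W=Y_r/Y_{r-1}$.
\item At least half of the vectors $ug_i$ are short, whereas $u\gamma$ is comparatively long.
\item A bounded operator $S$ on $W$ takes short vectors to short vectors, so for these $i$ the vector $Sug_i$ is close to the image of $\Sigma$.
\item Since $N$ is much larger than $n$, this forces $Su$ to be close to a multiple of $u$. Hence $u\gamma$ is an approximate eigenvector of $W$.
\end{enumerate}

We first prove the probabilistic estimates needed for Steps 2 and 4. For an operator $U:\ell_2^n\to\ell_2^{2n}$, write
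\[\ell(U)=(\E|U\gamma|^2)^{1/2}=n^{-1/2}\|U\|_{HS},\]
where $\|U\|_{HS}$ is the Hilbert--Schmidt norm. Note that $\ell(U)\leq\|U\|$. The notation $\dist$ will always refer to Euclidean distance.

\begin{lemma}\label{lem:smallball}
If $\|U\|\leq K$, $b\in\R^{2n}$ and $t\geq2K/\sqrt n$, then
\[\Prob\big[|U\gamma-b|\leq\ell(U)-t\big]\leq\exp(-nt^2/8K^2).\]
\end{lemma}

\begin{proof}
The function $f(x)=|Ux-b|$ is $K$-Lipschitz. The Gaussian Poincar\'e and concentration inequalities (see \cite{BLM}) state that $f(\gamma)$ has variance at most $K^2/n$, and that $\Prob[f(\gamma)\leq\E f(\gamma)-t']\leq\exp(-nt'^2/2K^2)$ for $t'>0$. Since $\E f(\gamma)^2=\ell(U)^2+|b|^2$, the first gives $\E f(\gamma)\geq\ell(U)-K/\sqrt n\geq\ell(U)-t/2$. Now apply the second with $t'=t/2$.
\end{proof}

In the next lemma it is essential that $T$ may be chosen after $\Gamma$, since $T$ will record the position of the chain. The proof includes a decoupling step of a kind familiar from the theory of random normed spaces (compare \cite{ST}).

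\begin{lemma}\label{lem:random}
With probability tending to 1, the matrix $\Gamma$ has the following two properties for every $T:\ell_2^n\to\ell_2^{2n}$ with $\|T\|\leq1$.
\begin{enumerate}[(i)]
\item With $\Gamma$ fixed, $\Prob_\gamma\big[\dist(T\gamma,T\Sigma)\geq\ell(T)-\eta\big]\geq1/4$.
\item Let $R:\ell_2^n\to\ell_2^{2n}$ have norm at most $9/\eta$ and let $t\geq0$. If $\dist(Rg_i,T\Sigma)\leq t$ for at least $N/2$ values of $i$, then $\ell(R-cT)\leq t+\eta$ for some scalar $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Whatever $\Gamma$ and $T$ are, Lemma \ref{lem:smallball} shows that for large $n$ the event in (i) fails with probability at most $\#\A\cdot\exp(-n\eta^2/8)$. This tends to zero by \eqref{eq:count}.

For (ii), put
\[\Delta(R,T)=\min\{\ell(R-cT):|c|\leq1/\eta\}\]
and $\zeta=\eta^2/12$. In the space of operators from $\ell_2^n$ to $\ell_2^{2n}$, with the operator norm, choose $\zeta$-nets inside the balls of radii $9/\eta$ and 1. By the usual volume estimate, we can do this so that their Cartesian product $\mathcal N$ has size $\exp(O(n^2))$.

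Let us call a family $(a_i)_{i\in I}$ of elements of $\A$, with $I\subset\{1,\dots,N\}$, a \emph{pattern} if $\#I\geq N/(4s+2)$ and $a_i(j)=0$ whenever $i$ and $j$ are distinct elements of $I$. There are at most $(\#\A+1)^N=\exp(O(n\log^2n))$ patterns. Fix a pattern and a pair $(R',T')\in\mathcal N$, and consider the event that
\begin{equation}\label{eq:bad}
|R'g_i-T'\Gamma a_i|\leq\Delta(R',T')-\eta/2\quad\text{for every }i\in I.
\end{equation}
Condition on the vectors $g_j$ with $j\notin I$. For $i\in I$ we then have
\[R'g_i-T'\Gamma a_i=U_ig_i-b_i,\qquad\text{where }U_i=R'-a_i(i)T',\]
and the vectors $b_i$ are fixed. Moreover $\|U_i\|\leq10/\eta$ and $\ell(U_i)\geq\Delta(R',T')$. The vectors $g_i$ with $i\in I$ are still independent, so for large $n$ Lemma \ref{lem:smallball} bounds the probability of \eqref{eq:bad} by
\[\exp\Big(-\frac{\eta^4n}{3200}\cdot\frac N{4s+2}\Big).\]
Since $nN\geq n^2\log n$, a union bound shows that with probability tending to 1 the event \eqref{eq:bad} occurs for no pattern and no pair in $\mathcal N$. Assume that this is so, and that \eqref{eq:sparse} holds.

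Now let $R,T,t$ be as in (ii). Choose a set $I_0$ of size at least $N/2$ and vectors $a_i\in\A$ such that $|Rg_i-T\Gamma a_i|\leq t$ for $i\in I_0$. Form a graph on $I_0$ by joining distinct $i$ and $j$ if $a_i(j)\ne0$ or $a_j(i)\ne0$. Any $k$ vertices span at most $sk$ edges, so every non-empty induced subgraph has a vertex of degree at most $2s$. By repeatedly selecting such a vertex and deleting it along with its neighbours, we obtain an independent set $I$ of size at least $\#I_0/(2s+1)$. Then $(a_i)_{i\in I}$ is a pattern.

Take $(R',T')\in\mathcal N$ with $\|R-R'\|\leq\zeta$ and $\|T-T'\|\leq\zeta$, and take $i\in I$ for which the inequality in \eqref{eq:bad} fails. Corollary \ref{cor:short}(i) gives $|g_i|\leq2$ and $|\Gamma a_i|\leq2/\eta$, so
\[\Delta(R',T')-\eta/2<|R'g_i-T'\Gamma a_i|\leq t+4\zeta/\eta.\]
Also $\Delta(R,T)\leq\Delta(R',T')+2\zeta/\eta$. It follows that $\Delta(R,T)\leq t+\eta/2+6\zeta/\eta=t+\eta$.
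\end{proof}

We shall call $Z$ an \emph{$(\eta,p)$-space} if $n\geq\eta^{-2}$ and $\Gamma$ satisfies the conclusions of Lemmas \ref{lem:Gamma} and \ref{lem:random}. Such spaces exist for every $\eta\in(0,1)$ and $p\in(1,2)$. From now on $\Gamma$ is fixed, and the only randomness is in $\gamma$.

We also need a substitute for orthogonal projections. Let us say that a Banach space $V$ is \emph{$\e$-Hilbert} if
\[\|x+y\|^2+\|x-y\|^2\leq2(1+\e)\big(\|x\|^2+\|y\|^2\big)\quad\text{for all }x,y\in V.\]
This property passes to closed subspaces, quotients and $\ell_2$-sums. It also passes to duals, since it is a bound on the norm of the operator $(x,y)\mapsto(x+y,x-y)$ on $V\oplus_2V$, whose adjoint is given by the same formula. Clarkson \cite{Clarkson} showed that for $1<p<2$ the space $\ell_p$ is $\e$-Hilbert with $1+\e=2^{2/p-1}$. The same is therefore true of every $(\eta,p)$-space.

By a \emph{quotient map} we mean a linear map that takes the open unit ball onto the open unit ball. The following lemma is a routine compactness statement.

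\begin{lemma}\label{lem:hilbert}
For every $d\in\N$ there exists $\e(d)>0$ such that the following hold for every $\e(d)$-Hilbert space $V$.
\begin{enumerate}[(i)]
\item If $\pi:V\to M$ is a quotient map and $\dim M\leq d$, then $M$ is $\sqrt2$-Euclidean and $\pi$ has a linear right inverse of norm at most $\sqrt2$.
\item If $M\subset V$ is a subspace with $\dim M\leq d$, then there is an operator $v:V\to\ell_2^d$ such that $\|v\|\leq1$ and $\|x\|\leq2|vx|$ for every $x\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (i) fails for quotient maps $\pi_k:V_k\to M_k$, where $V_k$ is $(1/k)$-Hilbert. We may assume that the $M_k$ have a common dimension $d'$. Using Auerbach bases, identify each $M_k$ with $\R^{d'}$ under a norm that lies between the $\ell_\infty$ and $\ell_1$ norms. Along a free ultrafilter these norms converge, uniformly on bounded sets, to the norm of a space $M$.

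The ultraproduct $H$ of the $V_k$ is $0$-Hilbert. Applying the defining inequality to $x+y$ and $x-y$ gives the reverse inequality, so $H$ is a Hilbert space. The maps $\pi_k$ induce a quotient map $\pi:H\to M$, whose restriction to $(\ker\pi)^\perp$ is an isometry onto $M$. Thus $M$ is Euclidean and $\pi$ has a linear isometric right inverse $L$.

For each standard basis vector $e_i$ of $\R^{d'}$, represent $Le_i$ by a bounded sequence $(x_{i,k})_k$. Then $\pi_kx_{i,k}\to e_i$ along the ultrafilter. After adding vectors whose norms tend to zero along the ultrafilter, we may assume that $\pi_kx_{i,k}=e_i$. The linear maps $L_k:e_i\mapsto x_{i,k}$ are uniformly bounded right inverses of the $\pi_k$, and $\|L_kx\|\to\|x\|_M$ along the ultrafilter for every $x$, hence uniformly on bounded sets. So for some $k$ we have that $\|L_k\|\leq\sqrt2$ and that $M_k$ is $\sqrt2$-Euclidean, which is a contradiction.

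For (ii), apply (i) to the restriction map $V^*\to M^*$, and let $L$ be the resulting right inverse. Then $L^*$ restricts to a projection of $V$ onto $M$ of norm at most $\sqrt2$. Since $M$ is $\sqrt2$-Euclidean, there is a linear map $w:M\to\ell_2^d$ with $\|x\|/2\leq|wx|\leq\|x\|/\sqrt2$ for $x\in M$. Let $v=wL^*|_V$.
\end{proof}

We may and shall take $\e(d)$ to be non-increasing in $d$.

\section{A short chain has a factor with an approximate eigenvector}

We now carry out the four steps. Their outcome is the following proposition, from which Theorem \ref{thm:main} will be deduced in the last subsection.

\begin{proposition}\label{prop:main}
Let $m\in\N$, $0<\theta\leq1/200$, $\eta=\theta^m$ and $1<p<2$. Let $Z$ be an $(\eta,p)$-space of dimension $n$, and let $F$ be an $\e(2n)$-Hilbert space. Then every chain of length at most $m$ in $Z\oplus_2F$ has a factor with a $170\theta$-eigenvector.
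\end{proposition}

We shall use two norms on the vector space $\R^n\oplus F$. We write $\|\cdot\|$ for the norm of $Z\oplus_2F$, and $\tn{\cdot}$ for the norm of $\ell_2^n\oplus_2F$, which is $\e(2n)$-Hilbert. The same symbols will denote the corresponding quotient norms. By Corollary \ref{cor:short}(ii),
\begin{equation}\label{eq:twonorms}
\|x\|\leq\tn{x}\leq(3/\eta)\|x\|,
\end{equation}
both in $\R^n\oplus F$ and in each of its quotients. In particular, the two norms have the same closed subspaces.

\subsection{Selecting the factor}

Let $(Y_r)$ be a chain of length at most $m$, and define
\[\sigma_r=\Big(\E\inf_{y\in Y_r}\tn{(\gamma,0)-y}^2\Big)^{1/2}.\]
Then $\sigma_0=1$ and the last $\sigma_r$ is zero. Let $r$ be the least index with $\sigma_r<\theta^r$, so that $1\leq r\leq m$, and put $\rho=\theta^r$. We have
\begin{equation}\label{eq:gap}
\eta\leq\rho\leq\theta,\qquad\sigma_r<\rho,\qquad\sigma_{r-1}\geq\rho/\theta.
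\end{equation}

Let $V=(\R^n\oplus F)/Y_{r-1}$ and let $W=Y_r/Y_{r-1}\subset V$. The norm of $W$ as a factor of the chain is the restriction of the quotient norm $\|\cdot\|$ on $V$. Let $J:\R^n\to V$ take $x$ to the class of $(x,0)$. Then $\tn{Jx}\leq|x|$ and $\tn{J\gamma}_{L_2}=\sigma_{r-1}$.

The space $(V,\tn{\cdot})$ is $\e(2n)$-Hilbert. By Lemma \ref{lem:hilbert}(ii), for every subspace $M\subset V$ of dimension at most $2n$ there is a linear map $v:V\to\ell_2^{2n}$ such that
\begin{equation}\label{eq:adapted}
|vx|\leq\tn{x}\ \text{ for }x\in V\qquad\text{and}\qquad\tn{x}\leq2|vx|\ \text{ for }x\in M.
\end{equation}
We shall say that such a map is \emph{adapted} to $M$.

Let $\pi:V\to V/W$ be the natural map. Its restriction to the closed subspace $W+J\R^n$ is a quotient map, for the norms $\tn{\cdot}$, onto the space $\pi J\R^n$, which has dimension at most $n$. Let $L$ be the right inverse provided by Lemma \ref{lem:hilbert}(i), and set
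\[h=L\pi J,\qquad u=J-h,\qquad\xi=u\gamma.\]
Then $\pi u=0$, so $u$ takes its values in $W$. Also $\tn{hx}\leq2\tn{\pi Jx}\leq2|x|$, and $\tn{\pi J\gamma}_{L_2}=\sigma_r$. Therefore
\begin{equation}\label{eq:h}
\tn{h\gamma}_{L_2}\leq2\rho\qquad\text{and}\qquad\tn{ux}\leq3|x|\ \text{ for every }x\in\R^n.
\end{equation}
We shall prove that $\xi$ is a $170\theta$-eigenvector of $(W,\|\cdot\|)$.

\subsection{Short vectors and long vectors}

First we transfer Corollary \ref{cor:short}(iii) to the space $V$.

\begin{lemma}\label{lem:nearSigma}
If $x\in V$ and $\|x\|<1$, then $\tn{x-Jz}\leq\|x\|+\eta$ for some $z\in\Sigma$.
\end{lemma}

\begin{proof}
Let $\|x\|<t<1$. By \eqref{eq:norm} and the definition of the quotient norm, $x$ is the class of a vector $(y+\Gamma a,f)$ with $|y|^2+\eta^2\|a\|_p^2+\|f\|_F^2<t^2$. Hence $\tn{x-J\Gamma a}<t$ and $\|a\|_p\leq1/\eta$. Corollary \ref{cor:short}(iii) gives $z\in\Sigma$ with $\tn{x-Jz}\leq t+\eta$. Since $\Sigma$ is finite, the result follows on letting $t$ decrease to $\|x\|$.
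\end{proof}

\begin{lemma}\label{lem:manyshort}
We have $\|ug_i\|\leq13\rho$ for at least $N/2$ values of $i$.
\end{lemma}

\begin{proof}
Let $v$ be adapted to $h\R^n$. By \eqref{eq:adapted} and \eqref{eq:h} we have $\ell(vh)\leq2\rho$. Using \eqref{eq:adapted} and \eqref{eq:frame}, we deduce that
\[\sum_{i=1}^N\tn{hg_i}^2\leq4\|vh\Gamma\|_{HS}^2\leq\frac{16N}n\|vh\|_{HS}^2=16N\ell(vh)^2\leq64N\rho^2.\]
So the number of $i$ with $\tn{hg_i}>12\rho$ is at most $64N/144<N/2$. For every other $i$,
\[\|ug_i\|\leq\|Jg_i\|+\tn{hg_i}\leq\eta+12\rho\leq13\rho.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:long}
We have $\|J\gamma\|_{L_2}\geq32\rho$ and $\|\xi\|_{L_2}\geq\rho/(5\theta)$.
\end{lemma}

\begin{proof}
Let $v$ be adapted to $J\R^n$ and let $T=vJ$. Then $\|T\|\leq1$, and $\ell(T)\geq\sigma_{r-1}/2\geq\rho/(2\theta)$ by \eqref{eq:adapted} and \eqref{eq:gap}. By Lemma \ref{lem:random}(i), with probability at least $1/4$ we have $\dist(T\gamma,T\Sigma)\geq\ell(T)-\eta$. On that event
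\[\|J\gamma\|\geq\ell(T)-2\eta.\]
Indeed, if $\|J\gamma\|\geq1$ this is trivial, and otherwise Lemma \ref{lem:nearSigma} and \eqref{eq:adapted} show that $\dist(T\gamma,T\Sigma)\leq\|J\gamma\|+\eta$. Consequently, using \eqref{eq:h} for the second inequality below,
\[\|J\gamma\|_{L_2}\geq\frac\rho{4\theta}-\rho\qquad\text{and}\qquad\|\xi\|_{L_2}\geq\frac\rho{4\theta}-3\rho.\]
Both assertions follow, because $\theta\leq1/200$.
\end{proof}

\subsection{Operators on the factor}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $S$ be an operator on $(W,\|\cdot\|)$ of norm at most 1. Let $v$ be adapted to the subspace $M=J\R^n+Su\R^n$, which has dimension at most $2n$, and put
\[T=vJ\qquad\text{and}\qquad R=vSu.\]
Then $\|T\|\leq1$. By \eqref{eq:twonorms} and \eqref{eq:h},
\[|Rx|\leq\tn{Sux}\leq(3/\eta)\|ux\|\leq(9/\eta)|x|,\]
so $\|R\|\leq9/\eta$.

By Lemma \ref{lem:manyshort}, there are at least $N/2$ indices $i$ with $\|Sug_i\|\leq13\rho<1$. For each of them, Lemma \ref{lem:nearSigma} gives $z\in\Sigma$ with $\tn{Sug_i-Jz}\leq14\rho$, and hence $\dist(Rg_i,T\Sigma)\leq14\rho$. Lemma \ref{lem:random}(ii) now provides a scalar $c$ with $\ell(R-cT)\leq15\rho$. The operator $Su-cJ$ takes its values in $M$, so \eqref{eq:twonorms} and \eqref{eq:adapted} imply that
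\[\|S\xi-cJ\gamma\|_{L_2}\leq2\ell(R-cT)\leq30\rho.\]

It remains to replace $J\gamma$ by $\xi$. These differ by $h\gamma$, and $\|h\gamma\|_{L_2}\leq2\rho$. Thus
\[|c|\,\|J\gamma\|_{L_2}\leq\|\xi\|_{L_2}+30\rho\leq\|J\gamma\|_{L_2}+32\rho,\]
and the first part of Lemma \ref{lem:long} shows that $|c|\leq2$. Using the second part, we conclude that
\[\|S\xi-c\xi\|_{L_2}\leq34\rho\leq170\theta\|\xi\|_{L_2}.\]
By homogeneity, this is condition (a) of Definition \ref{def:eigen}.

If $S$ has rank 1, write $Sx=\phi(x)w$, where $\|w\|=1$ and $\phi\in W^*$ has norm at most 1. The functional $\phi\circ u$ on $\ell_2^n$ has norm at most 3, and $n\geq\eta^{-2}$, so
\[\|S\xi\|_{L_2}\leq3/\sqrt n\leq3\rho\leq170\theta\|\xi\|_{L_2}.\]
This is condition (b).
\end{proof}

\subsection{Fixing the parameters and assembling the space}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $D_0=1$, and for $k\geq1$ define
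\[\theta_k=\frac1{200kD_{k-1}^2},\qquad\eta_k=\theta_k^k,\qquad D_k=\frac3{\eta_k}.\]
The sequence $(D_k)$ is increasing. Choose integers $0=d_0<d_1<d_2<\dots$ such that $\omega(d)\geq D_k$ for every positive integer $d\geq d_k$.

Suppose that spaces $Z_1,\dots,Z_{k-1}$ of dimensions $n_1,\dots,n_{k-1}$ have been chosen. Pick $p_k\in[3/2,2)$ so close to 2 that
\begin{equation}\label{eq:pk}
2^{2/p_k-1}\leq1+\e\big(\max\{d_k,2n_1,\dots,2n_{k-1}\}\big).
\end{equation}
Let $Z_k$ be an $(\eta_k,p_k)$-space, and let $n_k$ be its dimension. Our space is
\[X=\Big(\bigoplus_{k=1}^\infty Z_k\Big)_{\ell_2}.\]

For $1<p\leq2$, any two vectors in $\ell_p$ satisfy $\|x+y\|^2+(p-1)\|x-y\|^2\leq2\|x\|^2+2\|y\|^2$ (see \cite{BCL}). The same inequality with $1/2$ in place of $p-1$ passes to $\ell_2$-sums and quotients. It therefore holds in $X$, and $X$ is uniformly convex.

To prove (i), suppose that $X$ has a chain of length $m$ each of whose factors has a finite-dimensional decomposition with blocks of bounded dimension. As there are finitely many factors, we can find $d$ and $\lambda$ such that all the blocks have dimension at most $d$ and all the constants are at most $\lambda$. For $k\geq m$, let
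\[F_k=\Big(\bigoplus_{j<k}\ell_2^{n_j}\Big)_{\ell_2}\oplus_2\Big(\bigoplus_{j>k}Z_j\Big)_{\ell_2}.\]
By \eqref{eq:pk}, the space $F_k$ is $\e(2n_k)$-Hilbert. The spaces $Z_k\oplus_2F_k$ and $X$ consist of the same sequences, and Corollary \ref{cor:short}(ii) gives
\[\|x\|_X\leq\|x\|_{Z_k\oplus_2F_k}\leq D_{k-1}\|x\|_X.\]
We may therefore regard our chain as a chain in $Z_k\oplus_2F_k$, and the decompositions of its factors then have constants at most $\lambda D_{k-1}$. By Proposition \ref{prop:main}, applied with $k$ and $\theta_k$ in place of $m$ and $\theta$, one of these factors has a $170\theta_k$-eigenvector. Lemma \ref{lem:nobasis} yields
\[1\leq8d\cdot170\theta_k\cdot(\lambda D_{k-1})^2\leq\frac{7d\lambda^2}k,\]
which is false when $k$ is large. This proves (i).

To prove (ii), let $M\subset X$ have dimension $d$, and choose $k\geq0$ with $d_k\leq d<d_{k+1}$. The $\ell_2$-sum of the spaces $Z_j$ with $j>k$ is $\e(d_{k+1})$-Hilbert by \eqref{eq:pk}. So the image $M'$ of $M$ under the natural projection onto that sum is 2-Euclidean, by Lemma \ref{lem:hilbert}(ii). The $\ell_2$-sum of $Z_1,\dots,Z_k$ is $D_k$-Euclidean, and $M$ is contained in the $\ell_2$-sum of this space and $M'$. Hence $M$ is $\max\{2,D_k\}$-Euclidean, and $\max\{2,D_k\}\leq\omega(d)$.

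Finally, applying (i) to the chains $\{0\}\subset Y\subset X$ gives the last assertion of the theorem, and with it the negative answer to Question \ref{q:main}.
\end{proof}

\end{document}
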